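\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand\HH{\mathbb{H}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\EE{\mathbb{E}}
\newcommand\cR{\mathcal{R}}
\newcommand\cO{\mathcal{O}}
\newcommand\cY{\mathcal{Y}}
\newcommand\cP{\mathcal{P}}
\newcommand\cG{\mathcal{G}}
\newcommand\cI{\mathcal{I}}
\newcommand\cV{\mathcal{V}}
\newcommand\fn{\mathfrak{n}}
\newcommand\fp{\mathfrak{p}}
\newcommand\eps{\varepsilon}
\newcommand\PSL{\mathrm{PSL}}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Hecke Operators and Hyperbolic Counting at Every Centre}
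\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Huber's problem of counting the elements of a hyperbolic conjugacy class, for the modular group and for its cocompact quaternionic analogues. We prove that at \emph{every} centre the normalized remainder has a finite, positive variance and a limiting distribution. We also improve Good's bound $O(X^{2/3})$ by a power of $\log X$, again at every centre. The same method shows that the remainder in the hyperbolic circle problem is $o(X^{2/3})$ whenever exactly one of the two centres is a CM point.
\end{abstract}

\maketitle

\section{Introduction}

The normalized remainder in the Gauss circle problem has finite variance, by Cram\'er \cite{Cra}, and a limiting distribution, by Heath-Brown \cite{HB}. Phillips and Rudnick \cite{PR} raised the corresponding questions in the hyperbolic plane. Cherubini \cite{Che} showed that the mean square of the normalized hyperbolic remainder over radii in $[S,S+1]$ is $O(S)$. He obtained limiting distributions after integrating the remainder in the radius or in the centres; see also \cite{CR}. For the remainder itself there is an obstruction. The eigenvalues of the Laplacian near height $T$ might cluster at the scale $1/\log T$, and nobody knows how to rule this out.

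The pointwise problem is in a similar state. For balls of area about $X$, Selberg's bound for the remainder is $O(X^{2/3})$, and Good \cite{Goo} proved the same bound when a centre is replaced by a closed geodesic. The conjectured exponent $1/2$ has recently been reached for almost every centre, by Chatzakos and Dimakis \cite{CD} in the first problem and by Voskou \cite{Vos} in the second. Their method says nothing about a centre given in advance. Chatzakos, Cherubini, Lester and Risager \cite{CCLR} saved a power of $\log X$ when both centres are Heegner points, of different squarefree discriminants.

In this paper we prove results that hold at every centre, with no exceptional set and no Diophantine condition.

Let $\cR\subset M_2(\RR)$ be a maximal order in an indefinite quaternion algebra over $\QQ$ of discriminant $q$. Let $\cR_n$ be the set of its elements of determinant $n$, modulo $\pm1$, and put $\Gamma=\cR_1$. For $q=1$ this is $\PSL(2,\ZZ)$; otherwise $\Gamma$ is cocompact. Let $Y\subset\HH$ be the oriented axis of a hyperbolic element of $\Gamma$, and let $\Gamma_Y$ be its stabilizer. For $w\in\HH$ define
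\begin{equation}\label{eq:N}
N(s,Y,w)=\#\{\gamma\in\Gamma/\Gamma_Y:\ d(\gamma Y,w)\le s\}.
\end{equation}
If $\Gamma_Y$ is generated by $\gamma_0$, of translation length $\ell$, then \eqref{eq:N} is the number of conjugates $\gamma$ of $\gamma_0$ with $\sinh(d(w,\gamma w)/2)\le\sinh(\ell/2)\cosh s$. This is the counting problem of Huber \cite{Hub}, with $X=\cosh s$.

The eigenvalues $\lambda\le1/4$ give a main term $M(s,Y,w)$, defined in \eqref{eq:M}. For the modular group it equals $(6\ell/\pi)\sinh s$. We write
\[
E(s,Y,w)=N(s,Y,w)-M(s,Y,w),\qquad e(s,Y,w)=e^{-s/2}E(s,Y,w).
\]
Let $\phi_j$ be the real orthonormal Hecke--Maass forms, with eigenvalues $1/4+t_j^2$, and let $\phi_j(Y)$ be the integral of $\phi_j$ over $\Gamma_Y\backslash Y$. Set
\begin{equation}\label{eq:a}
a(t)=\frac{2\sqrt{2\pi}\;2^{-it}\,\Gamma(it)}{(1/2+it)\,\Gamma(1/4+it/2)^2}.
\end{equation}

\begin{theorem}\label{thm:dist}
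Let $Y$ be the axis of any hyperbolic element of $\Gamma$, and let $w$ be any point of $\HH$. Then $e(s,Y,w)$ is $B^2$-almost periodic in $s$, and it has a limiting distribution $\mu$ of mean zero. Its variance exists, is finite and strictly positive, and is given by
\begin{equation}\label{eq:var}
\lim_{S\to\infty}\frac1S\int_0^S e(s,Y,w)^2ds=\int_\RR x^2d\mu
=\frac12\sum_{t>0}|a(t)|^2\Big(\sum_{t_j=t}\phi_j(Y)\phi_j(w)\Big)^2 .
\end{equation}
\end{theorem}

Our second result improves Good's bound.

\begin{theorem}\label{thm:point}
Let $Y$ be as above and let $\eps>0$. For $s,S\ge2$, uniformly for $w$ in any compact subset of $\HH$, we have
\begin{gather}
E(s,Y,w)\ll e^{2s/3}\,s^{-1/24+\eps},\label{eq:point}\\
\int_S^{S+1}e(s,Y,w)^2ds\ll S^{7/8+\eps}.\label{eq:local}
\end{gather}
\end{theorem}

\begin{remark}
As far as we know, Good's bound had not been improved for any explicit $Y$ and $w$. Chatzakos and Petridis \cite{CP} gave a second proof of it, and they proved \eqref{eq:local} with $S^2$ on the right.
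\end{remark}

\begin{remark}
Since $\mu$ has mean zero and positive variance, $E(s,Y,w)=\Omega_\pm(e^{s/2})$ at every centre. For earlier mean value theorems, and $\Omega$-results at suitable centres, see Chatzakos \cite{Cha}.
\end{remark}

\subsection{Applications to the hyperbolic circle problem}

A \emph{CM point} is a point of $\HH$ fixed by a non-scalar element of $\cR$ of positive determinant. If $Y=z$ is such a point, then \eqref{eq:N} is the counting function of the hyperbolic circle problem, divided by $|\Gamma_z|$.

\begin{theorem}\label{thm:circle}
Let $z$ be a CM point. For every $w\in\HH$ that is not a CM point,
\[
E(s,z,w)=o(e^{2s/3})\qquad(s\to\infty).
\]
If $\Gamma=\PSL(2,\ZZ)$ and $w$ is algebraic of degree at least three, then $E(s,z,w)\ll e^{2s/3}s^{-1/12+\eps}$.
\end{theorem}

\begin{remark}
We do not lower the exponent $2/3$, and we prove nothing about the circle problem at a general pair of centres or on the diagonal $z=w$. The method needs one of the two objects to come from a quadratic field.
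\end{remark}

The proofs compare two ways of weighting the spectrum. Under the weights $\phi_j(Y)^2$, the Hecke eigenvalues are biased at the primes that split in the quadratic field of $Y$. Under the weights $\phi_j(w)^2$ they can be biased only through an \emph{imaginary} quadratic field. This field may change with the height $T$, but at each height there is at most one. When $Y$ is an axis its field is real, so the two biases never agree. Hence $\phi_j(Y)\phi_j(w)$ is smaller on average, by a power of $\log T$, than the Cauchy--Schwarz inequality suggests. We obtain this gain together with B\'erard's logarithmic gain \cite{Ber} for short spectral windows. B\'erard's gain alone just fails to bound the variance, and the two together suffice.

The closest earlier work is \cite{CCLR}, where a saving of this kind is proved for two Heegner points by means of Waldspurger's formula and fractional moments of $L$-functions. Decorrelation of two toric periods also underlies \cite{BB,BBR}, and in \cite{BBR} it is carried out directly on the periods. No formula of Waldspurger type is available at an arbitrary point, and we work throughout on the geometric side. Mili\'cevi\'c \cite{Mil} used the bias at CM points to produce large values of eigenfunctions. Our mollifiers are the truncated exponentials of Radziwi\l\l{} and Soundararajan \cite{RS}, and Lemma~\ref{lem:order} is an argument of Bourgain and Lindenstrauss \cite{BL}.

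\section{Spectral expansion}\label{sec:spec}

In this section we express the remainder as a spectral sum. From now on $Y$ is an oriented axis or a CM point, and $m\in\{1,0\}$ is its dimension. For $m=0$ we put $\phi(Y)=\phi(z)/|\Gamma_z|$. The centre $w$ lies in a fixed compact set $\Omega$. Implied constants may depend on $\Gamma$, $Y$, $\Omega$ and $\eps$.

For $(n,q)=1$ the Hecke operators are
\[
T_nf(x)=n^{-1/2}\sum_{g\in\Gamma\backslash\cR_n}f(gx).
\]
The sum has $\sigma(n)=\sum_{d\mid n}d$ terms. These operators are self-adjoint, and $T_nT_{n'}=\sum_{d\mid(n,n')}T_{nn'/d^2}$.

The symbol $\int\cdots d\phi$ denotes integration over the spectrum above $1/4$. It is the sum over the $\phi_j$ with $t_j>0$ together with, for $q=1$, the integral over the Eisenstein series $\mathcal E(\cdot,1/2+it)$, $t>0$, against $dt/2\pi$. We multiply each Eisenstein series by a constant of modulus one so that it is real, and we write $t_\phi$ for the spectral parameter of $\phi$. Since $\mathcal E(\cdot,1/2)=0$, for every $W>0$ we have
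\begin{equation}\label{eq:low}
\int_{t_\phi\le W}t_\phi^{-1}|\phi(Y)\phi(w)|\,d\phi\ll_W1 .
\end{equation}

Put $J(\rho)=2\cosh\rho$ if $m=1$ and $J(\rho)=2\pi\sinh\rho$ if $m=0$. For $\lambda=1/4+t^2\ge0$, let $\varphi_t$ be the solution of $(J\varphi')'+\lambda J\varphi=0$ with $\varphi(0)=1$ and $\varphi'(0)=0$. Define
\[
H_s(t)=\int_0^s\varphi_t(\rho)J(\rho)\,d\rho .
\]
Unfolding, in polar or Fermi coordinates about $Y$, gives
\begin{equation}\label{eq:coef}
\int_{\Gamma\backslash\HH}N(s,Y,x)\phi(x)\,dx=H_s(t_\phi)\phi(Y).
\end{equation}
The main term is
\begin{equation}\label{eq:M}
M(s,Y,w)=\sum_{1/4+t_j^2\le1/4}H_s(t_j)\phi_j(Y)\phi_j(w),
\end{equation}
where the constant function is included.

\begin{lemma}\label{lem:H}
We have $|\varphi_t|\le1$. If $T\ge1$, $\eta=1/(4T)$ and $0<t\le2T$, then $H_\eta(t)\gg\eta^{2-m}$. For $s\ge1$ and $t>0$,
\begin{equation}\label{eq:Hbound}
H_s(t)\ll e^{s/2}\,t^{-1}(1+t)^{(m-1)/2}.
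\end{equation}
If $m=1$, then $a(t)\ll1/t$ and
\begin{equation}\label{eq:Hasymp}
e^{-s/2}H_s(t)=\Re\big(a(t)e^{its}\big)+O\big(e^{-s}(1+t)^{-1}\big).
\end{equation}
\end{lemma}

\begin{proof}
The function $\lambda\varphi^2+\varphi'^2$ is non-increasing, so $|\varphi_t|\le1$. Since $J$ is increasing, the equation then gives $|\varphi_t'(\rho)|\le\lambda\rho$. Hence $\varphi_t\ge1/2$ on $[0,\eta]$ for $t\le2T$, which proves the lower bound. For $m=0$ the estimate \eqref{eq:Hbound} is classical; see \cite[Lemma 2.4]{Cham} or \cite[\S4]{Che}.

Let $m=1$. The function $u=\varphi_t\sqrt{\cosh\rho}$ satisfies $u''+t^2u=v$, where $v=u/(4\cosh^2\rho)\ll e^{-3\rho/2}$. Therefore
\[
u(s)=\cos ts+\int_0^s\frac{\sin t(s-x)}{t}\,v(x)\,dx .
\]
Extending the integral to infinity, we get
\[
u(s)=\Re(ce^{its})+O\big(e^{-3s/2}(1+t)^{-1}\big),\qquad u'(s)=\Re(itce^{its})+O(e^{-3s/2}),
\]
where $c=1-it^{-1}\int_0^\infty e^{-itx}v(x)dx\ll1+1/t$. Moreover
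\[
H_s(t)=-\frac{J(s)\varphi_t'(s)}{\lambda}=\frac{2\sqrt{\cosh s}}{\lambda}\Big(\frac{\tanh s}{2}\,u(s)-u'(s)\Big).
\]
This gives \eqref{eq:Hasymp}, and hence \eqref{eq:Hbound}, with $a(t)=\sqrt2\,c/(1/2+it)\ll1/t$. Finally $\varphi_t(\rho)={}_2F_1(\frac14+\frac{it}2,\frac14-\frac{it}2;\frac12;-\sinh^2\rho)$, and the expansion of this function at infinity identifies $a(t)$ with \eqref{eq:a}.
\end{proof}

For $0<\delta<1$, let $N_\delta(s)$ be the average of $N(s,Y,x)$ over the ball of centre $w$ and radius $\delta$. By the triangle inequality,
\[
N_\delta(s-\delta)\le N(s,Y,w)\le N_\delta(s+\delta).
\]
Averaging over this ball multiplies an eigenfunction by a factor $\tilde h_\delta(t)=1+O(\lambda\delta^2)$, and for real $t$ we have $\tilde h_\delta(t)\ll(1+\delta|t|)^{-3/2}$ (see \cite[\S4]{Che}). Define
\begin{equation}\label{eq:f}
f_\delta(s)=e^{-s/2}\int H_s(t_\phi)\tilde h_\delta(t_\phi)\phi(Y)\phi(w)\,d\phi .
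\end{equation}
By \eqref{eq:coef} and Parseval's identity, this integral converges absolutely and
\[
N_\delta(s)=M(s,Y,w)+O(\delta^2e^s)+e^{s/2}f_\delta(s).
\]
Since $|\partial_sH_s(t)|\le J(s)$, we conclude that for $s\ge2$
\begin{equation}\label{eq:sandwich}
e^{-\delta/2}f_\delta(s-\delta)-O(\delta e^{s/2})\le e(s,Y,w)\le e^{\delta/2}f_\delta(s+\delta)+O(\delta e^{s/2}).
\end{equation}

\section{Moments of Hecke eigenvalues}\label{sec:hecke}

In this section we estimate the averages of a short Hecke polynomial against the two systems of weights.

\subsection{The class group}

The elements of the quaternion algebra that commute with the stabilizer of $Y$ in $\mathrm{SL}(2,\RR)$ (its identity component, if $m=1$) form a quadratic field. This field is real if $m=1$ and imaginary if $m=0$. It meets $\cR$ in an order isomorphic to the order $\cO$ of some discriminant $D$. Let $\cY$ be the set of all oriented axes, respectively CM points, with this discriminant. Each $Y'\in\cY$ corresponds to an optimal embedding $\iota:\cO\to\cR$, the sign of $\iota(\sqrt D)$ being fixed by the orientation. The set $\Gamma\backslash\cY$ is finite.

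We recall the action of the narrow class group of $\cO$ on $\Gamma\backslash\cY$. By Eichler's theorem, every left ideal of $\cR$ has a generator of positive determinant (see \cite[Chapters 28 and 30]{Voi}). For an integral ideal $\fn$ of $\cO$ prime to $qD$, write $\cR\iota(\fn)=\cR g$ with $\det g>0$, and set $\fn*Y'=gY'$. If $(n,qD)=1$, the elements $g$ obtained from the ideals of norm $n$ represent, once each, the cosets in $\Gamma\backslash\cR_n$ for which $gY'\in\cY$. This is a local statement at the primes $p\mid n$. There $\cR\otimes\ZZ_p=\mathrm{End}(\cO\otimes\ZZ_p)$, and the lattices stable under the maximal order $\cO\otimes\ZZ_p$ are its fractional ideals.

The functions on $\Gamma\backslash\cY$ are spanned by functions $c$ such that $c(\fn*Y')=\chi(\fn)c(Y')$ for a character $\chi$ of the narrow class group. Hence $\phi(Y)$ is a fixed linear combination of finitely many periods
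\[
\phi(c)=\sum_{Y'\in\Gamma\backslash\cY}c(Y')\phi(Y').
\]
We fix one such pair $c,\chi$, and we put $b(n)=\sum_{N\fn=n}\chi(\fn)$. This is a real multiplicative function with $|b(p)|\le2$. For $(n,qD)=1$ and $Y'\in\cY$ we have
\begin{equation}\label{eq:return}
\sum_{\substack{g\in\Gamma\backslash\cR_n\\ gY'\in\cY}}c(gY')=b(n)c(Y').
\end{equation}

\subsection{The choice of primes}

Let $Z_0\le Z\le T^{1/100}$, where $Z_0$ is a large constant, and put
\[
K=2\lceil5\log\log Z\rceil,\qquad y=Z^{1/(2K)},
\]
\[
\cG=\{g\in\cR:\ 1\le\det g\le Z,\ d(gw,w)\le T^{-1/2}\}.
\]

\begin{lemma}\label{lem:order}
Either $\cG$ consists of scalars, or it is contained in an imaginary quadratic order $\cO'\subset\cR$.
\end{lemma}

\begin{proof}
Let $j$ generate the rotations about $w$, with $j^2=-1$. An element of $\cG$ of determinant $n$ has the form
\[
g=\sqrt n\,\big(\cos\theta+j\sin\theta+O(T^{-1/2})\big).
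\]
For $g,g'\in\cG$, the element $gg'-g'g$ of the lattice $\cR$ is therefore $O(ZT^{-1/2})$, so it vanishes.

If $g$ is not scalar, then $2g-\tr g=2\sqrt n\,(j\sin\theta+O(T^{-1/2}))$ is a non-zero element of $\cR$. Thus $|\sin\theta|\gg Z^{-1/2}$, and this traceless element has positive determinant. It follows that $\QQ(g)$ is an imaginary quadratic field. As it is its own centralizer, we may take $\cO'=\QQ(g)\cap\cR$.
\end{proof}

For the rest of this section we assume that either $\cG$ consists of scalars, in which case we set $\beta=1$, or it does not and $m=1$, in which case we set $\beta=1/2$.

\begin{lemma}\label{lem:primes}
There is a set $\cP$ of primes $p\le y$, $p\nmid qD$, with the following properties.
\begin{enumerate}
\item If $g\in\cG$ and $n=\det g$ is a product of at most $2K$ primes of $\cP$, then $n$ is a square and $g/\sqrt n\in\cR$.
\item We have $V:=\sum_{p\in\cP}b(p)^2/p\ge\beta\log\log Z-O(\log K)$.
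\end{enumerate}
\end{lemma}

\begin{proof}
For $p\nmid qD$ we have
\begin{equation}\label{eq:bsq}
b(p)^2=1+\Big(\frac Dp\Big)+\sum_{N\fp=p}\chi^2(\fp).
\end{equation}
Consequently, the sum of $b(p)^2/p$ over these primes up to $x$ equals $r\log\log x+O(1)$, where $r\in\{1,2\}$. If $\cG$ consists of scalars, we take all the primes $p\le y$, $p\nmid qD$, and both claims follow.

Otherwise, let $D'<0$ be the discriminant of $\cO'$ and let $\psi=(D'/\cdot)$. Put $y_1=(|D'|/5)^{1/(2K)}$ and
\[
\cP=\{p\le y:\ p\nmid qD,\ \text{and }p\le y_1\text{ or }\psi(p)=-1\}.
\]
To prove (1), write $n=n_1n_2$, where $n_2$ collects the primes with $\psi(p)=-1$. For such primes $\cO'/p\cO'$ is a field. Hence $n_2$ is a square and $g=\sqrt{n_2}\,g_1$, with $g_1\in\cO'$ of norm $n_1$. Now $n_1\le\max(1,|D'|/5)$, while the elements of $\cO'\setminus\ZZ$ have norm at least $|D'|/4$. So $n_1=1$ or $g_1\in\ZZ$, and (1) follows.

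We turn to (2). Let $x=\min(|D'|,y)$. The sum of $1/p$ over $y_1<p\le x$ is $O(\log K)$, so the primes up to $x$ contribute at least $\log\log x-O(\log K)$ to $V$. This suffices if $x=y$. Assume then that $x=|D'|<y$. We claim that
\begin{equation}\label{eq:onesided}
\sum_{\substack{x<p\le y\\ p\nmid qD}}\frac{b(p)^2\psi(p)}{p}\le O(1).
\end{equation}
Granting this, the primes in $(x,y]$ with $\psi(p)=-1$ contribute at least $\frac12(\log\log y-\log\log x)-O(1)$, which gives (2).

By \eqref{eq:bsq}, for $p\nmid qDD'$ the number $b(p)^2\psi(p)$ is the $p$-th coefficient of
\[
\mathcal L(s)=L(s,\psi)\,L\big(s,\psi\cdot(D/\cdot)\big)\,L_{\QQ(\sqrt D)}\big(s,\chi^2\cdot\psi\circ N\big).
\]
Here every character is replaced by the primitive character that induces it. We now use that $D>0>D'$. The first two characters are odd. The third is non-trivial at the real places, because $\chi^2$ is trivial there and $\psi\circ N$ is not. Thus all three factors are entire, and their conductors are at most $x^{O(1)}$.

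In the partial fraction expansion of $-\mathcal L'/\mathcal L$ (see \cite[Theorem 5.6]{IK}), every zero makes a negative contribution to the real part at a point $\sigma>1$. Therefore
\[
-\Re\frac{\mathcal L'}{\mathcal L}(\sigma)\le O(\log x)\qquad(1<\sigma\le2).
\]
Integrating, we find
\[
\log|\mathcal L(1+1/\log y)|-\log|\mathcal L(1+1/\log x)|\le O(1).
\]
By the Euler product, the left side differs from the sum in \eqref{eq:onesided} by $O(1)$. This proves the claim.
\end{proof}

\subsection{Two twisted moments}

We call $P=\sum_na_nT_n$ \emph{admissible} if the following three conditions hold:
\begin{itemize}
\item $P$ is the square of a real polynomial in the $T_p$, $p\in\cP$;
\item each $n$ with $a_n\ne0$ is a product of at most $2K$ primes of $\cP$, so that $n\le Z$;
\item $\sum|a_n|\le Z$.
\end{itemize}
Let $P(\phi)\ge0$ be the eigenvalue of $P$ on $\phi$, and define
\begin{equation}\label{eq:functionals}
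\EE_0P=\sum_{n\text{ square}}\frac{a_n}{\sqrt n},\qquad
\EE_\chi P=\sum_n\frac{a_nb(n)}{\sqrt n}.
\end{equation}

\begin{lemma}\label{lem:w}
If $P$ is admissible and $I\subset[T,2T]$ is an interval of length at most $1/\log T$, then
\[
\int_{t_\phi\in I}P(\phi)\phi(w)^2d\phi\ll\frac{T}{\log T}|\EE_0P|+T^{4/5}.
\]
\end{lemma}

\begin{proof}
Fix an even Schwartz function $\omega\ge0$ of exponential type at most $1/200$, with $\omega\ge1$ on $[-1,1]$. Choose $\tau\in I$ and set
\[
h(t)=\big(\omega((t-\tau)\log T)+\omega((t+\tau)\log T)\big)^2 .
\]
Then $h\ge1$ on $I$, and $h\ge0$ on $\RR\cup i\RR$. The associated kernel
\[
k(r)=\frac1{2\pi}\int_0^\infty h(t)P_{-1/2+it}(\cosh r)\,t\tanh(\pi t)\,dt
\]
is supported in $r\le(\log T)/100$. The Legendre function is $O(\min(1,(tr)^{-1/2}))$, by Mehler's integral. Hence $k(r)\ll T/\log T$ for all $r$, and $k(r)\ll T^{3/4}$ for $r>T^{-1/2}$.

We apply $P$ to the pretrace formula \cite[Theorem 7.4]{Iwa}. By positivity, the integral to be estimated is at most
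\[
\sum_n\frac{a_n}{\sqrt n}\sum_{g\in\cR_n}k(d(gw,w)).
\]
By Lemma~\ref{lem:primes}(1), the terms with $d(gw,w)\le T^{-1/2}$ add up to exactly
\[
\EE_0P\sum_{\gamma\in\Gamma,\ d(\gamma w,w)\le T^{-1/2}}k(d(\gamma w,w))\ll\frac{T}{\log T}|\EE_0P| .
\]
For each $n$ there are $O(\sigma(n)T^{1/100})$ other non-zero terms. Their total contribution is $O(Z^2T^{1/100}T^{3/4})=O(T^{4/5})$.
\end{proof}

\begin{lemma}\label{lem:Y}
If $P$ is admissible, then
\[
\int_{t_\phi\le2T}P(\phi)|\phi(c)|^2d\phi\ll T^{2-m}|\EE_\chi P|+Z^3 .
\]
\end{lemma}

\begin{proof}
Let $\eta=1/(4T)$, let $U(Y')$ be the $\eta$-neighbourhood of $Y'$, and set
\[
f=\sum_{Y'\in\cY}c(Y')\mathbf 1_{U(Y')}.
\]
By \eqref{eq:coef} we have $\langle f,\phi\rangle=H_\eta(t_\phi)\phi(c)$. Lemma~\ref{lem:H} and positivity show that the integral in the statement is $O(\eta^{2m-4}\langle Pf,f\rangle)$.

For $Y'\in\Gamma\backslash\cY$, let $\mathcal F(Y')$ be a bounded fundamental domain for $\Gamma_{Y'}$ in $U(Y')$. Unfolding gives
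\[
\langle T_nf,f\rangle=\frac1{\sqrt n}\sum_{Y'\in\Gamma\backslash\cY}\overline{c(Y')}
\sum_{g\in\Gamma\backslash\cR_n}\sum_{Y''\in\cY}c(Y'')\,
\mathrm{area}\big(\mathcal F(Y')\cap U(g^{-1}Y'')\big).
\]
Consider first the terms in which $g^{-1}Y''$ equals $Y'$ or, when $m=1$, its reverse. The reverse also belongs to $\cY$. By \eqref{eq:return}, these terms contribute $\kappa\,b(n)/\sqrt n$, where $\kappa\ll\eta^{2-m}$ does not depend on $n$.

In a remaining term, put $Y^*=g^{-1}Y''$. Let $\xi'$ and $\xi^*$ be the images of $\sqrt D$ under the embeddings attached to $Y'$ and $Y^*$. Then $\xi'\in\cR$ and $n\xi^*\in\cR$, so that
\[
\alpha=\frac{|\tr(\xi'\xi^*)|}{2|D|}\in\frac1{2Dn}\ZZ .
\]
If $Y'$ and $Y^*$ are disjoint, then $\alpha=\cosh d(Y',Y^*)$. If they are axes crossing at an angle $\theta$, then $\alpha=|\cos\theta|$. Two distinct axes of the discrete group $\Gamma$ have no common endpoint, and $Y^*$ is such an axis because $g^{-1}\Gamma g$ is commensurable with $\Gamma$. Hence $\alpha\ne1$, and so $|\alpha-1|\gg1/n$.

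Since $n\le T^{1/100}$, the sets $U(Y')$ and $U(Y^*)$ can meet only if $m=1$ and the axes cross. In that case $\sin\theta\gg n^{-1/2}$, and the intersection has area $O(\eta^2\sqrt n)$. For each $g$, only $O(1)$ elements $Y''$ come within distance one of $g\mathcal F(Y')$. Altogether
\[
\langle T_nf,f\rangle=\kappa\,\frac{b(n)}{\sqrt n}+O\big(m\,\sigma(n)\eta^2\big).
\]
Multiplying by $a_n$ and summing over $n$ completes the proof.
\end{proof}

\section{The spectral estimate}\label{sec:main}

In this section we prove the estimate on which all three theorems rest. For an interval $I$ define
\[
\nu(I)=\int_{t_\phi\in I}(1+t_\phi)^{(m-3)/2}|\phi(Y)\phi(w)|\,d\phi .
\]
For $T\ge2$, let $\cI(T)$ be the partition of $[T,2T)$ into $\lceil T\log T\rceil$ equal intervals, and set
\[
\cV(T)=\sum_{I\in\cI(T)}\nu(I)^2 .
\]

\begin{prop}\label{prop:main}
\leavevmode
\begin{enumerate}
\item If $Y$ is an axis, then $\cV(T)\ll(\log T)^{-9/8+\eps}$, uniformly for $w\in\Omega$.
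\item Let $Y$ be an axis or a CM point, and let $Z_0\le Z\le T^{1/100}$. If $\cG$ consists of scalars, then $\cV(T)\ll(\log T)^{-1}(\log Z)^{-1/4+\eps}$.
\end{enumerate}
\end{prop}

\begin{proof}
In (1) we may assume that $T$ is large, and we take $Z=T^{1/100}$. In both cases it is enough to prove that
\begin{equation}\label{eq:goal}
\sum_{I\in\cI(T)}\Big(\int_{t_\phi\in I}|\phi(c)\phi(w)|\,d\phi\Big)^2\ll\frac{T^{3-m}}{\log T}\,e^{-V/4}
\end{equation}
for each of the functions $c$, with $V$ as in Lemma~\ref{lem:primes}. Note that $0\le V\le4\log\log Z+O(1)$.

Let $\tau_K(x)=\sum_{i\le K}x^i/i!$. Since $K$ is even,
\[
\frac{d}{dx}\big(\tau_K(x)\tau_K(-x)\big)=\frac{x^K}{K!}\big(\tau_{K-1}(x)-\tau_{K-1}(-x)\big),
\]
which has the sign of $x$. Therefore $\tau_K(x)\tau_K(-x)\ge1$ for all real $x$. Define
\[
L=\sum_{p\in\cP}\frac{b(p)}{\sqrt p}\,T_p,\qquad A=\tau_K(-L/4),\qquad B=\tau_K(L/4).
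\]
Then $A(\phi)B(\phi)\ge1$ for every $\phi$.

We check that $A^2$ and $B^2$ are admissible. The norm $\|\sum a_nT_n\|=\sum|a_n|d(n)$, with $d$ the divisor function, is submultiplicative by the Hecke relations. We have $\|L/4\|\le2\sqrt y$, so $\|A\|,\|B\|\le y^K$ when $Z_0$ is large. Thus $\|A^2\|,\|B^2\|\le Z$, as required.

Next we interpret \eqref{eq:functionals} as expectations. Replace $T_p$ by $x_p=2\cos\theta_p$, so that $T_{p^i}$ becomes $U_i(\theta_p)=\sin((i+1)\theta_p)/\sin\theta_p$. The $U_i$ are orthonormal for the measure $(2/\pi)\sin^2\theta\,d\theta$ on $[0,\pi]$. Hence $\EE_0$ and $\EE_\chi$ are the expectations for independent variables $\theta_p$ whose densities with respect to this measure are
\[
\sum_{i\text{ even}}p^{-i/2}U_i(\theta)\qquad\text{and}\qquad\sum_{i\ge0}b(p^i)p^{-i/2}U_i(\theta).
\]
These densities are positive. Indeed, the first is the mean of the two functions $|1\pm p^{-1/2}e^{i\theta}|^{-2}$. The second equals the first if $p$ is inert in $\cO$. If $p$ splits and $b(p)=2\cos\vartheta$, it equals $(1-1/p)\prod_\pm|1-p^{-1/2}e^{i(\theta\pm\vartheta)}|^{-2}$.

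We have $\EE_0x_p=0$ and $\EE_\chi x_p=b(p)/\sqrt p$, and both second moments are $1+O(1/p)$. Expanding the exponential at each prime, we obtain for $|u|\le2$
\begin{equation}\label{eq:mgf}
\EE_0\,e^{uL}\ll e^{u^2V/2},\qquad\EE_\chi\,e^{uL}\ll e^{uV+u^2V/2}.
\end{equation}
Furthermore
\[
|\tau_K(x)-e^x|\le\frac{|x|^{K+1}e^{|x|}}{(K+1)!}\le3^{-K}e^{4|x|},
\]
so that $\tau_K(\pm L/4)^2\ll e^{\pm L/2}+9^{-K}e^{2|L|}$. By \eqref{eq:mgf}, the last term has expectation $O(9^{-K}e^{4V})$ in both models. This is $O(e^{-3V/8})$, because $K\ge10\log\log Z$. It follows that
\begin{equation}\label{eq:AB}
0\le\EE_\chi A^2\ll e^{-3V/8},\qquad0\le\EE_0B^2\ll e^{V/8}.
\end{equation}

Since $A(\phi)B(\phi)\ge1$, the Cauchy--Schwarz inequality gives
\[
\Big(\int_{t_\phi\in I}|\phi(c)\phi(w)|\,d\phi\Big)^2\le
\int_{t_\phi\in I}A(\phi)^2|\phi(c)|^2d\phi\int_{t_\phi\in I}B(\phi)^2\phi(w)^2d\phi .
\]
We bound the second factor by Lemma~\ref{lem:w}, and then we sum the first over $I$ by Lemma~\ref{lem:Y}. In view of \eqref{eq:AB}, the left side of \eqref{eq:goal} is
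\[
\ll\big(T^{2-m}e^{-3V/8}+Z^3\big)\Big(\frac{T}{\log T}e^{V/8}+T^{4/5}\Big).
\]
As $e^V\ll(\log T)^4$, this proves \eqref{eq:goal}.
\end{proof}

\section{Pointwise bounds}\label{sec:point}

In this section we prove \eqref{eq:point} and Theorem~\ref{thm:circle}. Put $\theta(T)=(\cV(T)\log T)^{1/2}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:dyadic}
\nu([T,2T))\ll T^{1/2}\theta(T).
\end{equation}
We insert \eqref{eq:low}, \eqref{eq:Hbound} and \eqref{eq:dyadic} in \eqref{eq:f}. Then \eqref{eq:sandwich} gives
\begin{equation}\label{eq:master}
e(s,Y,w)\ll\delta e^{s/2}+1+\sum_{T=2,4,8,\dots}\frac{T^{1/2}\theta(T)}{(1+\delta T)^{3/2}} .
\end{equation}

\begin{proof}[Proof of \eqref{eq:point}]
By Proposition~\ref{prop:main}(1) we have $\theta(T)\ll(\log T)^{-1/16+\eps}$. The sum in \eqref{eq:master} is therefore $O(\delta^{-1/2}(\log1/\delta)^{-1/16+\eps})$. The choice $\delta=e^{-s/3}s^{-1/24}$ gives the result.
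\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circle}]
Fix $Z\ge Z_0$. Only finitely many $g\in\cR$ satisfy $1\le\det g\le Z$ and $d(gw,w)\le1$. Since $w$ is not a CM point, only the scalars among them fix $w$. Hence $\cG$ consists of scalars for all large $T$. Proposition~\ref{prop:main}(2) gives $\limsup_T\theta(T)\ll(\log Z)^{-1/8+\eps}$, and $Z$ is arbitrary, so $\theta(T)\to0$.

The sum in \eqref{eq:master} is then $o(\delta^{-1/2})$ as $\delta\to0$. Taking $\delta=\delta_0e^{-s/3}$ we find $\limsup_s e^{-2s/3}|E(s,z,w)|\ll\delta_0$, for every $\delta_0>0$. This proves the first claim.

Now let $\Gamma=\PSL(2,\ZZ)$, and let $w$ be algebraic of degree at least three. A non-scalar element $\left(\begin{smallmatrix}g_1&g_2\\g_3&g_4\end{smallmatrix}\right)$ of $\cG$ has entries $O(Z^{1/2})$, and
\[
0<|g_3w^2+(g_4-g_1)w-g_2|\ll Z^{1/2}T^{-1/2}.
\]
By Liouville's inequality this is impossible for large $T$ if $Z$ is a small enough fixed power of $T$. Thus $\theta(T)\ll(\log T)^{-1/8+\eps}$, and we take $\delta=e^{-s/3}s^{-1/12}$ in \eqref{eq:master}.
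\end{proof}

\section{Variance and limiting distribution}\label{sec:dist}

In this section we prove \eqref{eq:local} and Theorem~\ref{thm:dist}. Let $Y$ be an axis, and write $e(s)=e(s,Y,w)$. For $W\ge2$ a power of two, define the trigonometric polynomial
\[
e_W(s)=\sum_{0<t_j<W}\Re\big(a(t_j)e^{it_js}\big)\phi_j(Y)\phi_j(w).
\]

\begin{lemma}\label{lem:ms}
The bound \eqref{eq:local} holds, and
\begin{equation}\label{eq:B2}
\limsup_{S\to\infty}\frac1S\int_0^S|e(s)-e_W(s)|^2ds\ll(\log W)^{-1/8+\eps}.
\end{equation}
\end{lemma}

\begin{proof}
Let $S$ be large, let $\delta=e^{-3S/2}$, and let $S-1\le s\le2S+1$. Then $\delta e^{s/2}\ll e^{-S/2}$. We insert \eqref{eq:Hasymp} in \eqref{eq:f}. By \eqref{eq:dyadic}, the error term contributes $O(e^{-s}\delta^{-1/2})=O(e^{-S/4})$, and the range $t_\phi>\delta^{-2}$ contributes $O(\delta^{1/2})$.

In the range $t_\phi<W$ we have $\tilde h_\delta(t_\phi)=1+O_W(\delta^2)$. The discrete spectrum there gives $e_W(s)+o(1)$ as $S\to\infty$. The continuous spectrum gives $o(1)$, by \eqref{eq:low} and the Riemann--Lebesgue lemma. These terms are also $O_W(1)$, uniformly for $w\in\Omega$. What is left is the real part of
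\[
F(s)=\int_{W\le t_\phi\le\delta^{-2}}a(t_\phi)\tilde h_\delta(t_\phi)\,e^{it_\phi s}\phi(Y)\phi(w)\,d\phi .
\]
Since $e_W$ is bounded and uniformly continuous, \eqref{eq:sandwich} shows that for $S\le s\le2S$
\begin{equation}\label{eq:diff}
|e(s)-e_W(s)|\le2|F(s-\delta)|+2|F(s+\delta)|+o(1).
\end{equation}

Let $1\le H\le S$. We majorize the indicator function of $[S-1,S+H+1]$ by a non-negative function of integral $O(H)$ whose Fourier transform is supported in $[-1/H,1/H]$. Expanding the square and using $a(t)\ll1/t$, we get
\[
\frac1H\int_{S-1}^{S+H+1}|F(s)|^2ds\ll\sum_{\mathrm{dist}(I,I')\le1/H}\nu(I)\nu(I').
\]
Here $I$ and $I'$ run over the intervals of $\cI(T)$, for the powers of two $T$ in $[W,\delta^{-2}]$. An interval of $\cI(T)$ lies within distance $1/H$ of $O(1+H^{-1}\log T)$ such intervals. By the inequality $2\nu(I)\nu(I')\le\nu(I)^2+\nu(I')^2$ and Proposition~\ref{prop:main}(1), the sum is
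\[
\ll\sum_{\substack{W\le T\le\delta^{-2}\\ T\text{ a power of }2}}\Big(1+\frac{\log T}{H}\Big)(\log T)^{-9/8+\eps}.
\]
Note that $\log T\le3S$ in this sum. For $H=1$ and $W=2$ it is $O(S^{7/8+\eps})$, which proves \eqref{eq:local}. For $H=S$ it is $O((\log W)^{-1/8+\eps})$. With \eqref{eq:diff}, this gives \eqref{eq:B2} for averages over $[S,2S]$, and a dyadic decomposition gives it for averages over $[0,S]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
By \eqref{eq:B2}, the function $e$ is $B^2$-almost periodic, and its mean and mean square are the limits of those of $e_W$. The mean of $e_W$ is zero, and its mean square is the sum on the right of \eqref{eq:var}, restricted to $t<W$. This series therefore converges, and it equals the variance of $e$.

Every $B^2$-almost periodic function has a limiting distribution $\mu$ (see \cite{ANS}). At the points where $|e(s)|>2\|e_W\|_\infty$ we have $e(s)^2\le4|e(s)-e_W(s)|^2$. By \eqref{eq:B2}, these points make an arbitrarily small contribution to the mean square when $W$ is large. Hence the first two moments of $\mu$ agree with those of $e$.

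It remains to show that the variance is positive. Suppose that it is zero. Since $a(t)\ne0$, all the inner sums in \eqref{eq:var} vanish, and so the discrete spectrum contributes nothing to \eqref{eq:f}. We claim that $f_\delta$ then converges to a continuous function as $\delta\to0$, locally uniformly in $s$. This is clear if $\Gamma$ is cocompact, because then $f_\delta=0$.

For the modular group, Hecke's formula expresses the period of $\mathcal E(\cdot,u)$ over $\Gamma_Y\backslash Y$ as a constant multiple of
\[
\frac{D^{u/2}\,\Gamma(u/2)^2}{\Gamma(u)\,\zeta(2u)}\,\zeta(u,Y),
\]
where $\zeta(u,Y)$ is a partial zeta function of the order $\cO$. On the line $u=1/2+it$, the first factor is $O(t^{-1/2+\eps})$ for $t\ge1$. The approximate functional equation gives $\int_T^{2T}|\zeta(1/2+it,Y)|^2dt\ll T^{1+\eps}$. By Young's bound \cite{You}, we have $\mathcal E(w,1/2+it)\ll t^{3/8+\eps}$ on compact sets. In view of \eqref{eq:Hbound}, the range $T\le t\le2T$ of the Eisenstein integral in \eqref{eq:f} is $O(T^{-1/8+\eps})$, uniformly in $\delta$. This proves the claim.

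By \eqref{eq:sandwich}, the function $N(s,Y,w)$ is then continuous for $s>2$. This is impossible, because it is integer-valued and unbounded.
\end{proof}

\end{document}
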